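\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Localisation and Poisson statistics for the spectrum of Brownian motion on the continuum random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the individual eigenfunctions and the local eigenvalue statistics of the Laplacian on the continuum random tree. Almost surely, every eigenfunction with a large eigenvalue $\lambda$ decays exponentially away from its maximum, on the length scale $\lambda^{-1/3}$. The rate is deterministic, and along a typical arc the amplitude falls on average by exactly the factor $e^{-\pi/\sqrt3}$ from one zero to the next. For almost every tree, the rescaled eigenvalues and their centres of localisation are locally a Poisson process. This establishes the fracton picture of Alexander and Orbach for the mean-field scaling limit of critical percolation. The results apply to the slow modes of simple random walks on conditioned Galton-Watson trees and on large critical clusters in high dimensions.
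\end{abstract}

\section{Introduction}

The aim of this article is to determine what the eigenfunctions of Brownian motion on Aldous's continuum random tree \cite{Aldous3} look like, and how its eigenvalues are spaced. The diffusion was constructed by Krebs \cite{Krebs}. Croydon \cite{C08} proved that it is the scaling limit of the simple random walks on discrete trees whose search-depth functions converge to the Brownian excursion. We will show that its eigenfunctions are exponentially localised, and that its eigenvalues have Poisson statistics.

As in \cite{C08}, the motivation comes from transport on critical percolation clusters. Alexander and Orbach \cite{AO} gave the name \emph{fractons} to the vibrational modes of such a cluster, and the theory that grew from their paper makes two kinds of prediction, see \cite{AAEO,NYO,RT}. The first is that the density of modes is governed by the spectral dimension $4/3$. The second concerns a single mode: it should be localised, on a length comparable with its own wavelength. In the intrinsic metric of a high-dimensional cluster, this length is $\lambda^{-1/3}$ for a mode with eigenvalue $\lambda$.

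The first prediction is now well understood in the mean-field setting. The exponent $4/3$ was established for trees by Barlow and Kumagai \cite{BK}, and for high-dimensional percolation by Kozma and Nachmias \cite{KN}. Croydon and Hambly \cite{CH} proved a Weyl law for the continuum random tree, and its fluctuations were studied in \cite{CCH}. Recently, Blanc-Renaudie and Hutchcroft \cite{BRH} showed that high-dimensional critical clusters converge to this tree in the resistance metric, and Cabezas, Croydon and Fribergh \cite{CCF} obtained the scaling limit of the discrete time walk, with its heat kernel in continuous time. These results do not describe individual eigenfunctions of large index. As far as we know, the second prediction has remained open, even on the continuum random tree.

Localisation and Poisson statistics are classical for Schr\"odinger operators with random potentials \cite{GMP,Minami,Molchanov}, including operators on certain trees \cite{AW}. For percolation on regular trees, Becker and Oltman \cite{BO} have excluded absolutely continuous spectrum just above the critical point. Our setting has no potential and no disorder parameter. All the randomness lies in the geometry, which is statistically the same at every scale. It is this scale invariance that drives the proofs.

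Let $(\T,d,\mu)$ be the continuum random tree of unit mass, coded by the normalised Brownian excursion under a probability measure $\PP$. Let $\En$ be its natural resistance form, so that Brownian motion corresponds to $\frac12\En$. We consider the eigenvalue problem
\[\En(\varphi,f)=\lambda\int_\T\varphi f\,d\mu\qquad\mbox{for all }f\mbox{ of finite energy}.\]
Write $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ for the eigenvalues, and $\varphi_k$ for corresponding real eigenfunctions, orthonormal in $L^2(\mu)$. Let $x_k$ be any point at which $|\varphi_k|$ is maximal. The arc between $x$ and $x'$ is denoted $[[x,x']]$.

\begin{thm}\label{loc}
There exist deterministic constants $\gamma,\nu\in(0,\infty)$, related by
\[\gamma=\frac{\pi\nu}{\sqrt3},\]
such that the following hold $\PP$-a.s.\\
(a) Every eigenvalue is simple.\\
(b) For each $\varepsilon>0$ there is a deterministic $C$ such that, for all large $k$,
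\[|\varphi_k(x)|\le\lambda_k^C\exp\left(-(\gamma-\varepsilon)\lambda_k^{1/3}d(x_k,x)\right),\qquad\forall x\in\T.\]
(c) For $\mu$-a.e.\ $x$, we have $\lambda_k^{-1/3}\log|\varphi_k(x)|+\gamma d(x_k,x)\to0$.\\
(d) For $\mu\otimes\mu$-a.e.\ $(x,x')$, the number of zeros of $\varphi_k$ on $[[x,x']]$ is $(\nu d(x,x')+o(1))\lambda_k^{1/3}$.
\end{thm}

Part (b) allows no exceptional subsequence of eigenfunctions, and part (c) shows that its rate is sharp. By (c) and (d), the mean decay between consecutive zeros is by the factor $e^{-\gamma/\nu}=e^{-\pi/\sqrt3}$, which does not depend on any choice of normalisation. This is an exact form of the prediction in \cite{AAEO} that fractons lie at the Ioffe-Regel limit, where the decay length and the wavelength are comparable.

To state our second result, recall from \cite{CH} that $\#\{k:\lambda_k\le\lambda\}\sim C_0\lambda^{2/3}$ for a deterministic $C_0\in(0,\infty)$. Thus the points
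\[\xi_k:=C_0\lambda_k^{2/3},\qquad k\ge1,\]
have asymptotic density one. The theorem below is quenched, in that the tree is fixed and only the point of observation in the spectrum is averaged.

\begin{thm}\label{poisson}
For $\PP$-a.e.\ tree, if $t$ is uniform on $[0,\tau]$, then as $\tau\to\infty$ the point process $\sum_k\delta_{(\xi_k-t,\,x_k)}$ converges in distribution to a Poisson process on $\mathbb{R}\times\T$ with intensity $d\xi\,\mu(dx)$. In particular, $\PP$-a.s.,
\begin{equation}\label{gaps}
\lim_{K\to\infty}\frac1K\#\{1\le k\le K:\xi_{k+1}-\xi_k>a\}=e^{-a},\qquad\forall a\ge0.
\end{equation}
\end{thm}

These results have consequences for discrete models. Let $G_n$ be random finite connected graphs with effective resistance $R_n$, and let $\pi_n$ be the stationary law of the simple random walk. Suppose that, for some possibly random $a_n>0$,
\begin{equation}\label{ghp}
(G_n,R_n/a_n,\pi_n)\Rightarrow(\T,d,\mu)
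\end{equation}
in the Gromov-Hausdorff-Prohorov topology. Denote the eigenvalues of the transition matrix by $1=\beta_0^n>\beta^n_1\ge\dots$, and set $\lambda_k^n:=2|E(G_n)|a_n(1-\beta^n_k)$. Define $\varphi_k^n$ (normalised in $L^2(\pi_n)$), $x_k^n$ and $\xi_k^n$ as above.

\begin{cor}\label{graphs}
Assume (\ref{ghp}) and fix $\varepsilon>0$. There is a constant $C$ such that, with probability tending to one as $n\to\infty$ and then $K\to\infty$,
\[|\varphi^n_K(x)|\le(\lambda^n_K)^C\exp\left(-(\gamma-\varepsilon)(\lambda_K^n)^{1/3}R_n(x_K^n,x)/a_n\right),\qquad\forall x\in G_n,\]
and $|K^{-1}\#\{1\le k\le K:\xi^n_{k+1}-\xi^n_k>a\}-e^{-a}|\le\varepsilon$ for every $a\ge0$.
\end{cor}

Condition (\ref{ghp}) holds for the trees of \cite{C08}, and hence for critical finite variance Galton-Watson trees conditioned on their size. By \cite{BRH} and \cite[Theorem 1.3(ii)]{CCF}, it also holds for critical percolation clusters in high dimensions conditioned to have at least $n$ vertices, with $a_n$ a constant multiple of the square root of the volume. We stress that the corollary concerns the bottom of the spectrum, with the limits taken in the stated order. We do not treat indices that grow like a power of $n$.

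Section \ref{prelim} collects background material and ends with an overview of the proof. Sections \ref{branch} and \ref{average} contain the two main estimates. The three results above are then proved in Sections \ref{locsec}, \ref{poissec} and \ref{graphsec}, respectively.

\section{Preliminaries}\label{prelim}

\subsection{Laplacians on real trees}

By a tree we mean a compact real tree $(T,d)$ with a root $\rho$ and a finite non-atomic Borel measure $\mu$ of full support. Its mass is $\sigma=\sigma(T)$, its height is $h(T)$, its length measure is $\ell$, and $B(x,r)$ is an open ball. The resistance form is $\En(f,g)=\int f'g'\,d\ell$, defined on absolutely continuous functions with derivative in $L^2(\ell)$, see \cite{AEW,Kigami}. It satisfies
\begin{equation}\label{holder}
|f(x)-f(y)|^2\le d(x,y)\En(f,f).
\end{equation}
We define $\lambda_k$ and $\varphi_k$ as in the introduction, and put $N(\lambda):=\#\{k\ge0:\lambda_k\le\lambda\}$. The tree $aT$ is obtained by multiplying distances by $a$ and masses by $a^2$. This multiplies eigenvalues by $a^{-3}$.

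Fix a base point $y$, and let $T_x$ be the set of points that $x$ separates from $y$. Testing the eigenvalue equation against integrals of functions along arcs from $y$ shows that the derivative of an eigenfunction in the direction away from $y$ is
\begin{equation}\label{deriv}
\varphi'(x)=\lambda\int_{T_x}\varphi\,d\mu,\qquad\ell\mbox{-a.e.}
\end{equation}
Next, set $Q_\Lambda(x):=\sum_{\lambda_k\le\Lambda}\varphi_k(x)^2$. Averaging (\ref{holder}) over a ball gives
\begin{equation}\label{sob}
f(x)^2\le\frac{2\|f\|_2^2}{\mu(B(x,r))}+2r\En(f,f),\qquad\mbox{and hence}\qquad Q_\Lambda(x)\le\frac{2}{\mu(B(x,r))}+2r\Lambda,
\end{equation}
where the second bound follows by taking $f=\sum_{\lambda_k\le\Lambda}\varphi_k(x)\varphi_k$.

Imposing $f(\rho)=0$ gives the Dirichlet eigenvalues $\kappa_1\le\kappa_2\le\dots$. They interlace the $\lambda_k$, so their counting function satisfies $N-1\le N^D\le N$. The Dirichlet Green operator $G$ has as its kernel the height of the common ancestor of two points. This lies in $[0,h]$, and so $\kappa_1\ge1/(\sigma h)$.

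If $z\in\mathbb{C}$ is not a Dirichlet eigenvalue, then $u:=(1-zG)^{-1}1$ is the unique solution of the eigenvalue equation away from $\rho$ that has $u(\rho)=1$. The Weyl function of $T$ is
\begin{equation}\label{weylfn}
m_T(z):=z\int u\,d\mu=\sum_jc_j\frac{z\kappa_j}{\kappa_j-z},
\end{equation}
where $c_j\ge0$ are the squared coefficients of the constant function in the Dirichlet eigenbasis, so that $\sum_j c_j=\sigma$. We have $\En(u,f)-z\int uf\,d\mu=-m_T(z)f(\rho)$ for every $f$. It follows that $-u/m_T$ is the resolvent kernel at $\rho$, and we obtain
\begin{equation}\label{resolvent}
\sum_k\frac{\varphi_k(\rho)^2}{\lambda_k-z}=-\frac1{m_T(z)},\qquad m_T'(z)=\int u^2\,d\mu.
\end{equation}
When two trees are glued at their roots, their Weyl functions add.

\subsection{Continuum random tree properties}

Let $\Theta$ be the law of the tree coded by an excursion under It\^o's measure, normalised so that $\Theta(h>a)=1/(2a)$. Let $(t_i,T_i)$ be a Poisson process with intensity $4\,dt\,\Theta(dT)$. We write $\Sp_t$ for the interval $[0,t]$, rooted at $t$, with $T_i$ attached at $t_i$ whenever $t_i\le t$. Then $a\Sp_t$ has the law of $\Sp_{at}$, and $t\mapsto\sigma(\Sp_t)$ is a $\frac12$-stable subordinator. We will use the following known facts.

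\begin{enumerate}
\item[(P1)] \emph{Scaling} \cite[Chapter XII]{RY}. The measure $\Theta$ is the law of $\sqrt s\,\T$, with $s$ having density proportional to $s^{-3/2}$. It is also the law of $aT$, with $a$ having density $1/(2a^2)$ and $T$ distributed as $\Theta(\cdot\,|\,h=1)$. The law of $\T$ is unchanged by re-rooting at a $\mu$-random point \cite{Aldous2}.
\item[(P2)] \emph{Spinal decomposition} \cite{DLG}. Under $\Theta(dT)\mu(dx)$, the pair $(T,x)$ is distributed as $(\Sp_t,0)$, with $t$ chosen according to Lebesgue measure.
\item[(P3)] \emph{Cutting.} For $y\in T$, let $D_y$ be the tree of descendants of $y$, and $A_y$ the rest of $T$, both rooted at $y$. Then, for $F\ge0$,
\[\Theta\left[\int F(A_y,D_y)\,\ell(dy)\right]=\iint\sigma(A)F(A,D)\,\Theta(dA)\Theta(dD).\]
Indeed, the sub-trees above a level $b$ form a Poisson process with intensity $L^b(dy)\Theta(dD)$, where the local times $L^b$ satisfy $\mu=\int L^b\,db$, see \cite{DLG}. The identity follows from Mecke's formula and re-rooting.
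\item[(P4)] \emph{Volume growth} \cite{Cvol}. Almost surely, for every $\varepsilon>0$ and all small $r$, we have $r^{2+\varepsilon}\le\mu(B(x,r))\le r^{2-\varepsilon}$ for all $x\in\T$. By (\ref{sob}), it follows that $\sup_xQ_\Lambda(x)\le\Lambda^{2/3+\varepsilon}$ for all large $\Lambda$.
\item[(P5)] \emph{Weyl law} \cite{CH}. For $\T$, we have $\lambda^{-2/3}N(\lambda)\to C_0$ almost surely, and $\lambda^{-2/3}\E N(\lambda)\to C_0$.
\item[(P6)] \emph{Self-similarity} \cite{Aldous4}. The branch point of three independent $\mu$-random points splits $\T$ into three pieces whose masses have the Dirichlet$(\frac12,\frac12,\frac12)$ law. Rescaled to unit mass, the pieces are independent copies of $\T$, independent of the masses.
\end{enumerate}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\begin{lem}\label{moments}
For the tree $\T$ and $\Lambda\ge1$, we have $\E N(\Lambda)^2\le\E\int Q_\Lambda^2\,d\mu\le C\Lambda^{4/3}$. Moreover, $\E N^D(\lambda)\le C\lambda^{2/3}$ for all $\lambda>0$.
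\end{lem}
\begin{proof}
The normalised excursion $W$ is the modulus of a three-dimensional Brownian bridge. Hence $\PP(\mu(B(\rho,r))<s)\le\PP(\max_{[0,s]}W\ge r)\le Ce^{-cr^2/s}$ for $s\le1$, which gives $\E\mu(B(\rho,r))^{-2}\le Cr^{-4}$ for $r\le1$. The first claim follows from re-rooting, (\ref{sob}) with $r=\Lambda^{-1/3}$, and $N(\Lambda)=\int Q_\Lambda d\mu$. This also proves the second claim for $\lambda\ge1$. For $\lambda<1$, apply Cauchy-Schwarz to $N^D(\lambda)\le N(1)\one_{\{h\ge1/\lambda\}}$, using the Gaussian tail of $h$.
\end{proof}

\subsection{Overview of proof}

For a fixed value of $\lambda$, the eigenvalue equation along an arc of the tree is a one-dimensional Schr\"odinger equation. Its potential is a L\'evy noise, whose jumps are the Weyl functions of the sub-trees attached to the arc. In Section \ref{branch} we study this equation using products of random matrices. The growth rate and the density of zeros are boundary values of the real and imaginary parts of one analytic function, as in \cite{JM,Thouless}. Scaling forces this function to be a multiple of $(-z)^{1/3}$, which yields the constant $\pi/\sqrt3$. For related calculations with L\'evy potentials, see \cite{BT}.

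An eigenvalue depends on the whole tree, so estimates at fixed $\lambda$ do not apply to it directly. In Section \ref{average} we overcome this by dilating one small sub-tree while keeping the rest of the tree fixed. The eigenvalues then move monotonically, and integrating over the dilation replaces a sum over eigenvalues by an integral over $\lambda$. This is a geometric version of the spectral averaging of Simon and Wolff \cite{SW}; random edge lengths play a similar role in \cite{KP}. It gives localisation. Combined with interlacing, in the manner of \cite{CGK}, it also shows that very small gaps are rare.

Finally, we cut the tree into many independent pieces by iterating (P6), as was done in \cite{CH}. By localisation, most eigenvalues barely notice the cuts, and the superposition of the spectra of the pieces is nearly Poisson. This follows the general scheme of \cite{Minami,Molchanov}. An almost sure statement like (\ref{gaps}) was proved for the Anderson model by Klopp \cite{Klopp}.

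\section{Growth and oscillation along an arc}\label{branch}

Consider the Poisson process $(t_i,T_i)$, and write $m_i:=m_{T_i}$. Suppose $z$ is not a Dirichlet eigenvalue of any $T_i$. On a bounded interval, all but finitely many $T_i$ have $|z|\sigma h\le\frac12$, and for these (\ref{weylfn}) gives $|m_i(z)|\le2|z|\sigma(T_i)$. Thus the $m_i(z)$ are locally summable, and the equation
\begin{equation}\label{ode}
v'_r=v'_0-\sum_{t_i\le r}m_i(z)v_{t_i},\qquad r\ge0,
\end{equation}
has a unique solution for given initial data. By (\ref{deriv}) and (\ref{weylfn}), a solution of the eigenvalue equation on $\Sp_t$ away from its root restricts to a solution of (\ref{ode}) with $v_0'=0$.

The transfer matrix $M_t(z):(v_0,v_0')\mapsto(v_t,v_t')$ has determinant one, and
\begin{equation}\label{norm}
\|M_t(z)^{\pm1}\|\le e^t\prod_{t_i\le t}(1+|m_i(z)|).
\end{equation}
Transfer matrices across disjoint intervals of equal length are independent and identically distributed. From now on, $v_r(z)$ is the solution with initial data $e_1=(1,0)$. For $\lambda>0$, we let $Z_t(\lambda)$ be its number of zeros in $(0,t]$.

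We start with a moment bound for $m^*(T):=\sup_{|z|=1}|m_T(z)|$.

\begin{lem}\label{jumps}
We have $\Theta[(1+m^*)^{1/7}-1]<\infty$.
\end{lem}
\begin{proof}
By (\ref{weylfn}), $m^*\le\sigma\max_j\kappa_j/|\kappa_j-1|$. On $\{\sigma\le\frac12,h\le1\}$ this is at most $2\sigma$, which is integrable on that set. The complement has finite measure, so it remains to bound the tail of $m^*$.

For $x\ge2$, the event $\{m^*>2x^3\}$ requires that either $\sigma>x$, or $\sigma\le x$ and $|\kappa_j-1|\le x^{-2}$ for some $j$. The first possibility has measure $Cx^{-1/2}$. For the second, write the tree as $\sqrt s\,\T$. For each $j$, the set of admissible $s$ has $s^{-3/2}ds$-measure at most $Cx^{-2}\kappa_j(\T)^{-1/3}$, and is empty unless $\kappa_j(\T)\le2x^{3/2}$. By Lemma \ref{moments}, the sum over $j$ has mean at most $Cx^{-3/2}$. Hence $\Theta(m^*>2x^3)\le Cx^{-1/2}$, which suffices.
\end{proof}

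By (\ref{norm}) and Campbell's formula, it follows that $\sup_{|z|=1,\,r\le t}\|M_r(z)^{\pm1}\|$ has a finite moment of order $1/7$ for each $t$.

\begin{lem}\label{lyap}
There exists $\gamma\ge0$ such that the following hold for each $\varepsilon>0$.\\
(a) For every sufficiently small $s>0$, there is a $C$ such that
\[\E\exp\left(s\big|\log\|M_t(1)e_1\|-\gamma t\big|\right)\le Ce^{s\varepsilon t},\qquad\forall t\ge0.\]
(b) If $|z|=1$ and $z$ is close enough to $1$, then $\limsup_{t\to\infty}|t^{-1}\E\log\|M_t(z)e_1\|-\gamma|\le\varepsilon$.
\end{lem}
\begin{proof}
We first check that no finite union of lines in $\mathbb{R}^2$ is almost surely invariant under $M_1(1)$. Fix $e\neq0$, and let $\tilde v$ be the solution with initial data $e$. By Mecke's formula, an almost sure property of the Poisson process persists when a point $(r,T)$ is added, for $dr\,\Theta(dT)$-a.e.\ choice of this point. Adding it changes the data at $r$ from $(\tilde v_r,\tilde v'_r)$ to $(\tilde v_r,\tilde v'_r-m_T(1)\tilde v_r)$. Since $\tilde v_r\ne0$ for a.e.\ $r$, the resulting direction of $M_1(1)e$ is an injective function of $m_T(1)$. On trees with $\sigma h<1$, the quantity $m_T(1)=\sum_{j\geq0}\int G^j1\,d\mu$ strictly increases under dilation, and so has a non-atomic law by (P1). This proves the claim.

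For such products, with a finite logarithmic moment, the theorem of Furstenberg and Kifer (\cite{FK}, see also \cite[Chapter III]{BL}) gives a constant $\gamma\ge0$ such that $n^{-1}\E\log\|M_n(1)e\|\to\gamma$, uniformly over real unit vectors $e$. Separating real and imaginary parts shows that the same holds for complex unit vectors. Fix $n$ for which the error is at most $\varepsilon/2$.

A second order Taylor expansion now shows that $\E\|M_n(1)e\|^{\pm s}\le e^{sn(\pm\gamma+\varepsilon)}$ for all unit $e$ and all small $s$. Iterating this over consecutive intervals of length $n$ proves (a). For (b), note that $M_n(z)\to M_n(1)$ almost surely as $z\to1$ on the unit circle. By dominated convergence, $|n^{-1}\E\log\|M_n(z)e\|-\gamma|\le\varepsilon$ for all complex unit $e$ when $z$ is near $1$. This can be iterated in the same way.
\end{proof}

\begin{lem}\label{zeros}
We have $\E Z_t(1)\le Ct$ for all $t>0$, and $\nu:=\lim_{t\to\infty}t^{-1}\E Z_t(1)$ exists. For each $\varepsilon>0$ and every sufficiently small $s>0$, there is a $C$ such that
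\[\E\exp\left(s\max_{r\le t}|Z_r(1)-\nu r|\right)\le Ce^{s\varepsilon t},\qquad\forall t\ge0.\]
\end{lem}
\begin{proof}
Let $a<b$ be consecutive zeros, or let $a=0$ and $b$ be the first zero. On $[a,b]$, the derivative vanishes or changes sign, so $\max|v'|\le\sum_{a<t_i\le b}|m_i|\max|v|$. Also $\max|v|\le(b-a)\max|v'|$. Therefore either $b-a>1$ or $\sum_{a<t_i\le b}(|m_i|\wedge1)\ge1$. It follows that
\[Z_t(1)\le t\one_{\{t>1\}}+\sum_{t_i\le t}(|m_i(1)|\wedge1).\]
By Lemma \ref{jumps}, the right-hand side has mean at most $Ct$, and has all exponential moments.

The Wronskian of two solutions of (\ref{ode}) is constant, so their numbers of zeros in an interval differ by at most one. Hence $|\E Z_{t+t'}-\E Z_t-\E Z_{t'}|\le1$, which gives the existence of $\nu$. Similarly, $Z_{jn}$ differs by at most $j$ from a sum of $j$ independent copies of $Z_n$. Taking $n$ large and then $s$ small, we obtain $\E e^{s|Z_t-\nu t|}\le Ce^{s\varepsilon t/2}$. Since $Z_r$ is increasing in $r$, summing this bound over integer times controls the maximum.
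\end{proof}

We next relate the two constants.

\begin{lem}\label{thouless}
We have $\gamma=\pi\nu/\sqrt3>0$.
\end{lem}
\begin{proof}
For $z\notin[0,\infty)$, the solution $v(z)$ is proportional on $[0,r]$ to the function $u$ of the tree $\Sp_r$. Thus $v_r(z)\ne0$ and $-v'_r/v_r=m_{\Sp_r}(z)$. By (\ref{weylfn}),
\[F_t(z):=-\log v_t(z)=\int_0^tm_{\Sp_r}(z)\,dr=\int_0^\infty\left(\frac1{\lambda-z}-\frac1\lambda\right)\varsigma(d\lambda)\]
for a positive measure $\varsigma$. Since $v_t$ is meromorphic in $z$, the imaginary part of $F_t$ is locally bounded up to the real axis. Hence $\varsigma$ has density $\pi^{-1}\mathrm{Im}F_t(\lambda+i0)$.

We claim that this density is $Z_t(\lambda)$. Suppose $\lambda$ is not a Dirichlet eigenvalue of any $T_i$, and that $v_t(\lambda)\ne0$. As $z\to\lambda$ from the upper half-plane, $v_r(z)$ and $v_r'(z)$ converge uniformly in $r\le t$. The function $r\mapsto\mathrm{Im}F_r(z)=-\arg v_r(z)$ is continuous and increasing. It is asymptotically constant away from the zeros of $v(\lambda)$. At each zero, $v'(\lambda)$ is continuous and non-zero, so $\mathrm{Re}\,v_r(z)$ is strictly monotone nearby. The argument therefore changes there by $\pi+o(1)$, proving the claim.

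By scaling, $Z_t(\lambda)$ has the law of $Z_{t\lambda^{1/3}}(1)$. Lemma \ref{zeros} and dominated convergence now give
\begin{equation}\label{cuberoot}
\lim_{t\to\infty}\frac1t\E\log v_t(z)=\nu\int_0^\infty\lambda^{1/3}\left(\frac1\lambda-\frac1{\lambda-z}\right)d\lambda=\frac{2\pi\nu}{\sqrt3}(-z)^{1/3}.
\end{equation}
We have $|v_t'/v_t|\le C_z\sigma(\Sp_t)$ and $\E\log(1+\sigma(\Sp_t))=O(\log t)$. Thus $t^{-1}\E\log\|M_t(z)e_1\|$ converges to the real part of (\ref{cuberoot}). Letting $z\to1$ on the unit circle and applying Lemma \ref{lyap}(b), we find that $\gamma=(2\pi\nu/\sqrt3)\cos(\pi/3)$.

Finally, $-m_{\Sp_r}(-1)$ is the minimum of $\En(f,f)+\|f\|_2^2$ over functions equal to one at the root. For $r\ge1$, it is at least the corresponding minimum for the part of $\Sp_r$ lying over $[r-1,r]$. This has a positive mean that does not depend on $r$. So (\ref{cuberoot}) is positive at $z=-1$, and $\nu>0$.
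\end{proof}

We summarise these estimates using the single random variable
\begin{equation}\label{xdef}
X_t(\lambda):=\left|\log\|(v_t,\lambda^{-1/3}v_t')\|-\gamma\lambda^{1/3}t\right|+\max_{r\le t}\left|Z_r(\lambda)-\nu\lambda^{1/3}r\right|,
\end{equation}
where $v=v(\lambda)$. It has the law of $X_{t\lambda^{1/3}}(1)$. The preceding lemmas and the Cauchy-Schwarz inequality give the following.

\begin{propn}\label{ld}
For each $\varepsilon>0$, there exist $s\in(0,1)$ and $C$ such that $\E e^{sX_t(\lambda)}\le Ce^{s\varepsilon\lambda^{1/3}t}$ for all $t,\lambda>0$.
\end{propn}

\section{Averaging over the size of a sub-tree}\label{average}

Fix $\Lambda\ge1$. We call a tree $D$ \emph{small} if $h(D)\le\Lambda^{-1/3}$ and $\sigma(D)\le\frac12\Lambda^{-2/3}$. Such a tree has $\kappa_1\ge2\Lambda$. For $0<\lambda\le\Lambda$, its solution $u=\sum_{j\ge0}(\lambda G)^j1$ satisfies
\begin{equation}\label{small}
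1\le u\le2,\qquad0<m_D(\lambda)\le\Lambda^{1/3}.
\end{equation}
The basic estimate is deterministic.

\begin{lem}\label{dilate}
Let $A$ and $D$ be trees, and let $\lambda_k^a$, $\varphi_k^a$ be the eigenvalues and eigenfunctions of the tree formed by gluing $A$ and $aD$ at their roots. If $\Psi:\mathbb{R}_+\to[0,\infty]$ is measurable and vanishes outside $(0,\Lambda]$, then
\[\int_0^\infty\one_{\{aD\text{ is small}\}}\sum_k\Psi(\lambda_k^a)\left(\int_{aD}(\varphi^a_k)^2d\mu\right)\frac{da}a\le\int_0^\Lambda\Psi(\lambda)\frac{d\lambda}{2\lambda}.\]
\end{lem}
\begin{proof}
Write $m(a,\lambda):=m_{aD}(\lambda)$, and let $y$ be the common root. For $aD$ small and $0<\lambda\le\Lambda$,
\[m(a,\lambda)=\sum_{j\ge0}a^{3j+2}\lambda^{j+1}\int_DG^j1\,d\mu,\]
and the coefficients are positive. Hence $a\,\partial_am\ge2\lambda\,\partial_\lambda m>0$.

On $aD$, an eigenfunction with eigenvalue $\lambda$ equals its value at $y$ times $u$, and $\int u^2d\mu=\partial_\lambda m$. By (\ref{resolvent}), the sum of $\varphi_k^a(y)^2$ over the eigenspace of $\lambda$ equals $1/(m_A'+\partial_\lambda m)$ if $m_A(\lambda)+m(a,\lambda)=0$, and is zero otherwise. Thus the sum in the statement is the sum of
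\[\Psi(\lambda)\frac{\partial_\lambda m}{m_A'+\partial_\lambda m}\]
over the roots $\lambda$ of this equation. Each root is a smooth function of $a$, with $d\lambda/da=-\partial_am/(m_A'+\partial_\lambda m)$. Since $m$ is strictly increasing in $a$, a given $\lambda$ is a root for at most one $a$. Changing variables from $a$ to $\lambda$, we obtain the integral of $\Psi\,\partial_\lambda m/(a\,\partial_am)\le\Psi/(2\lambda)$ over a subset of $(0,\Lambda]$.
\end{proof}

To apply this to a random tree $T$, we attach to each eigenfunction the measure
\begin{equation}\label{omega}
\omega_k(dy):=h(D_y)\one_{\{D_y\text{ is small}\}}\left(\int_{D_y}\varphi_k^2\,d\mu\right)\ell(dy).
\end{equation}

\begin{propn}\label{avg}
If $\Psi(A,\lambda)\in[0,\infty]$ is measurable and vanishes for $\lambda\notin(0,\Lambda]$, then
\[\Theta\left[\sum_k\int\Psi(A_y,\lambda_k)\,\omega_k(dy)\right]\le\int_0^\Lambda\Theta\big[\sigma(T)\Psi(T,\lambda)\big]\frac{d\lambda}\lambda.\]
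\end{propn}
\begin{proof}
Apply (P3). By (P1), the measure $h(D)\Theta(dD)$ is the law of $aD$, where $D$ has height one and $a$ has density $1/(2a)$. Now use Lemma \ref{dilate} for each fixed $A$ and $D$.
\end{proof}

We need to know that $\omega_k$ is not too light. By Fubini's theorem, its total mass is
\begin{equation}\label{mass}
|\omega_k|=\int\varphi_k^2\,q\,d\mu,\qquad\mbox{where}\quad q(x):=\int_{[[\rho,x]]}h(D_y)\one_{\{D_y\text{ is small}\}}\ell(dy)\le\Lambda^{-2/3}.
\end{equation}
Set $\Omega_t:=\{x:q(x)<t^2/2\}$. It is immediate that
\begin{equation}\label{light}
|\omega_k|<t^2/4\quad\mbox{implies}\quad\int_{\Omega_t}\varphi_k^2\,d\mu>1/2.
\end{equation}

\begin{lem}\label{cover}
For $t>0$ and $\Lambda\ge1$, we have $\Theta[\mu(\Omega_t);\sigma\le2]\le Ct\Lambda^{1/3}$.
\end{lem}
\begin{proof}
We use (P2). Points of height less than $t$ contribute at most $t$. Suppose $x$ has height $b\ge t$, and let $y$ be its ancestor at distance $t$. If $D_y$ is small, then so is $D_{y'}$ for every $y'\in[[y,x]]$. As $h(D_{y'})\ge d(y',x)$, we then have $q(x)\ge t^2/2$.

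The tree $D_y$ has the law of $\Sp_t$. Since $\Theta(h>a)=1/(2a)$ and the mass of $\Sp_t$ is $\frac12$-stable, it fails to be small with probability at most $Ct\Lambda^{1/3}$. Independently, the rest of the tree has mass at most $2$ with probability at most $Ce^{-c(b-t)}$. Integrating over $b$ completes the proof.
\end{proof}

The first application is to close pairs of eigenvalues.

\begin{propn}\label{nocluster}
The eigenvalues of $\T$ are almost surely simple, and
\[\lim_{\eta\to0}\limsup_{\tau\to\infty}\frac1\tau\E\#\{k\ge1:\xi_k\le\tau,\ \xi_{k+1}-\xi_k\le\eta\}=0.\]
\end{propn}
\begin{proof}
Suppose $0<\lambda_k\le\lambda_{k+1}\le\Lambda$ and $D_y$ is small. The constraint $f(y)=0$ has codimension one, so the constrained problem has an eigenvalue in $[\lambda_k,\lambda_{k+1}]$. This is a Dirichlet eigenvalue of $A_y$, because $D_y$ has none below $2\Lambda$.

For simplicity of the spectrum, let $\Psi(A,\lambda)$ be the indicator that $\lambda\le\Lambda$ is a Dirichlet eigenvalue of $A$. The right-hand side in Proposition \ref{avg} is then zero. So, $\Theta$-a.e., a multiple eigenvalue $\lambda_k\le\Lambda$ has $|\omega_k|=0$. This is impossible, since $q>0$ $\mu$-a.e.\ by Lemma \ref{cover} when $\sigma\le2$. As $\Lambda$ is arbitrary, scaling gives the claim.

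Increasing the mass of a tree by a factor in $[1,2]$ divides all the $\xi_k$ by that factor. It thus suffices to prove the second claim under $\Theta(\cdot\,;1\le\sigma\le2)$. Take $\eta\le1$, and define $\Lambda$ by $C_0\Lambda^{2/3}=\tau+1$. The indices to be counted have $\lambda_{k+1}\le\Lambda$ and $\lambda_{k+1}-\lambda_k\le\delta:=C\eta\Lambda^{1/3}$. Fix $\varepsilon\in(0,1)$, put $t=\varepsilon\Lambda^{-1/3}$, and divide these indices into three classes.

Those with $\lambda_k\le\varepsilon\Lambda$ contribute at most $C(\varepsilon\Lambda)^{2/3}$, by Lemma \ref{moments}. By (\ref{light}), those with $|\omega_k|<t^2/4$ number at most $2\int_{\Omega_t}Q_\Lambda d\mu$. By Cauchy-Schwarz and Lemmas \ref{moments} and \ref{cover}, they contribute at most $C\varepsilon^{1/2}\Lambda^{2/3}$.

For the remaining indices, let $\Psi(A,\lambda)$ be the indicator that $\sigma(A)\le2$, that $\varepsilon\Lambda<\lambda\le\Lambda$, and that $A$ has a Dirichlet eigenvalue in $[\lambda,\lambda+\delta]\cap[0,\Lambda]$. Each remaining index has $\int\Psi(A_y,\lambda_k)\omega_k(dy)\ge t^2/4$. By Proposition \ref{avg}, (P1) and Lemma \ref{moments}, their contribution is at most
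\[\frac4{t^2}\cdot\frac{\delta}{\varepsilon\Lambda}\,\Theta\left[\sigma N^D(\Lambda);\sigma\le2\right]\le C\varepsilon^{-3}\eta\Lambda^{2/3}.\]
Divide by $\tau$, and let $\tau\to\infty$, then $\eta\to0$, and then $\varepsilon\to0$.
\end{proof}

\section{Localisation of eigenfunctions}\label{locsec}

We now combine Propositions \ref{ld} and \ref{avg}. The statements of Theorem \ref{loc} are unaffected by dilation, so we work under $\Theta$, on the event $\{1\le\sigma\le2\}$. Fix $\varepsilon\in(0,\gamma/2)$, and take $s$ from Proposition \ref{ld}.

For a leaf $x$ and another point $y$, let $X^{x,y}(\lambda)$ be the quantity (\ref{xdef}) for the arc from $x$ to $y$, with $x$ in the role of $0$ and the sub-trees attached to the interior of the arc in the role of the $T_i$. Recall that $\mu$-a.e.\ point is a leaf.

\begin{propn}\label{centre}
Almost everywhere, for all large $k$, there exist $y\in T$ and a measurable function $Y\ge0$ on $T$ with the following properties, where $\lambda=\lambda_k$ and $\varphi=\varphi_k$. First,
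\begin{equation}\label{integral}
\int_T\exp\left(s\big(Y(x)-2\varepsilon\lambda^{1/3}d(x,y)\big)\right)\mu(dx)\le\lambda^6.
\end{equation}
Second, for $\mu$-a.e.\ $x$ and every $b\in[[x,y]]$,
\begin{align}
\left|\log|\varphi(x)|+\gamma\lambda^{1/3}d(x,y)\right|&\le Y(x)+4\log\lambda,\label{amp}\\
\left|\#\{\mbox{zeros of $\varphi$ on }[[x,b]]\}-\nu\lambda^{1/3}d(x,b)\right|&\le Y(x).\label{nodes}
\end{align}
\end{propn}
\begin{proof}
Let $\Lambda$ be a power of two. For a tree $A$ with root $y$, set
\[\Psi(A,\lambda):=\one_{\{\sigma(A)\le2,\ \Lambda/2<\lambda\le\Lambda\}}\int_A\exp\left(s\big(X^{x,y}(\lambda)-2\varepsilon\lambda^{1/3}d(x,y)\big)\right)\mu(dx).\]
We take the integral to be infinite if $\lambda$ is a Dirichlet eigenvalue of one of the sub-trees rooted at a branch point of $A$. This affects only countably many $\lambda$ for each $A$. By (P2) and Proposition \ref{ld},
\[\Theta[\sigma\Psi(T,\lambda)]\le C\int_0^\infty e^{-s\varepsilon\lambda^{1/3}t}\,dt\le C.\]
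Proposition \ref{avg}, Lemma \ref{cover} with $t=\Lambda^{-2}$, and the Borel-Cantelli lemma now show that, almost everywhere, for all large $\Lambda$,
\begin{equation}\label{bc}
\sum_k\int\Psi(A_y,\lambda_k)\,\omega_k(dy)\le\Lambda,\qquad\mu(\Omega_{\Lambda^{-2}})\le\Lambda^{-3/2}.
\end{equation}
By (P4), we may also assume that $\sup Q_\Lambda\le\Lambda$.

Take $\lambda_k\in(\Lambda/2,\Lambda]$. Then $\varphi^2\le\Lambda$, so (\ref{light}) and (\ref{bc}) give $|\omega_k|\ge\Lambda^{-4}/4$. By (\ref{small}) and (\ref{mass}), the points $y$ with $|\varphi(y)|<\Lambda^{-3}$ have $\omega_k$-measure at most $4\Lambda^{-6}\int q\,d\mu\le8\Lambda^{-6}$. Hence (\ref{bc}) provides a point $y$, which is not a branch point, such that
\[D_y\mbox{ is small},\qquad\Lambda^{-3}\le|\varphi(y)|\le\Lambda^{1/2},\qquad\Psi(A_y,\lambda)\le8\Lambda^5.\]

For a leaf $x\in A_y$, put $Y(x):=X^{x,y}(\lambda)$. As $\Psi(A_y,\lambda)$ is finite, $\lambda$ is not a Dirichlet eigenvalue of any sub-tree attached to $[[x,y]]$. So $\varphi=\varphi(x)v(\lambda)$ along this arc. At $y$, the derivative of $\varphi$ in the direction of $D_y$ is $m_{D_y}(\lambda)\varphi(y)$. By (\ref{small}), with $t=d(x,y)$,
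\[|\varphi(y)|\le|\varphi(x)|\,\|(v_t,\lambda^{-1/3}v_t')\|\le3|\varphi(y)|.\]
In particular $\varphi(x)\neq0$, and (\ref{amp}) and (\ref{nodes}) follow from the definition (\ref{xdef}).

On $D_y$, we have $1\le\varphi/\varphi(y)\le2$ and $\lambda^{1/3}d(\cdot,y)\le1$. So the two inequalities hold there with $Y:=\nu$. Finally, (\ref{integral}) follows from the bound on $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Part (a) is contained in Proposition \ref{nocluster}, and the relation between the constants is Lemma \ref{thouless}.

For (b), take $y$ from Proposition \ref{centre}, and set $\alpha:=(\gamma-2\varepsilon)\lambda^{1/3}$ and $f(x):=|\varphi(x)|e^{\alpha d(x,y)}$. By (\ref{integral}) and (\ref{amp}), $\int f^sd\mu\le\lambda^{10}$. To turn this into a uniform bound, let $f$ attain its maximum $f^*$ at $x^*$. Every point of $T_x$ is further from $y$ than $x$ is, so (\ref{deriv}) gives
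\[|\varphi'(x)|\le2\lambda f^*e^{-\alpha d(x,y)},\qquad\ell\mbox{-a.e.}\]
For large $\lambda$, it follows that $|\varphi|\ge|\varphi(x^*)|/2$, and hence $f\ge f^*/4$, on $B(x^*,1/(8\lambda))$. This ball has mass at least $\lambda^{-3}$ by (P4). Therefore $f^*\le4\lambda^{13/s}$. Since $|\varphi(x_k)|\ge\sigma^{-1/2}$, we deduce that
\begin{equation}\label{close}
d(x_k,y)\le C\lambda^{-1/3}\log\lambda.
\end{equation}
Replacing $y$ by $x_k$ thus costs only a power of $\lambda$, and we obtain (b) with $2\varepsilon$ in place of $\varepsilon$.

For (c) and (d), Markov's inequality and (\ref{integral}) show that
\begin{equation}\label{markov}
Y(x)\le2\varepsilon\lambda_k^{1/3}d(x,y)+8s^{-1}\log\lambda_k
\end{equation}
outside a set of $\mu$-measure $\lambda_k^{-2}$. These measures are summable by (P5). So, for $\mu$-a.e.\ $x$, (\ref{markov}) holds for all large $k$. Together with (\ref{amp}) and (\ref{close}), this proves (c) up to an error $2\varepsilon\,\mathrm{diam}\,T$. For (d), split $[[x,x']]$ at the branch point $b$ of $x$, $x'$ and $y$, and apply (\ref{nodes}) to $[[x,b]]$ and $[[x',b]]$. The error is at most $4\varepsilon\,\mathrm{diam}\,T$. Letting $\varepsilon\to0$ along a sequence completes the proof.
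\end{proof}

\section{Convergence of local eigenvalue statistics}\label{poissec}

Split $\T$ as in (P6), and repeat this in each piece, using fresh random points. At generation $n$ there are $3^n$ pieces, with masses $\Delta_i$, separated by fewer than $3^n$ cut points. Given the masses, the pieces are independent rescaled copies of $\T$. A single mass fraction $\beta$ satisfies $\PP(\beta\le b)=\sqrt b$, so $\E\beta^2=1/5$ and
\begin{equation}\label{squares}
\E\sum_i\Delta_i^2=(3/5)^n.
\end{equation}
In particular, the largest mass tends to zero almost surely. So does the largest diameter, since the sum of the fourth powers of the diameters has mean $C(3/5)^n$.

Fix a generation $n_0$. For each of its pieces, fix a continuous function $f_j\ge0$ supported in $[-L,L]$. Let $f(\xi,x):=f_j(\xi)$ when $x$ is in piece $j$, with cut points assigned arbitrarily. We will study
\[I(\tau):=\frac1\tau\int_0^\tau\exp\Big(-\sum_{k\ge1}f(\xi_k-t,x_k)\Big)dt.\]
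Put $n:=\lfloor(\log\tau)/10\rfloor$, so that $3^n\le\tau^{0.11}$. Define $\tilde I(\tau)$ in the same way as $I(\tau)$, but using the positive eigenvalues of the pieces of generation $n+1$, each regarded as a separate tree. An eigenvalue of such a piece is tested against the function $f_j$ of its ancestor in generation $n_0$.

\begin{lem}\label{match}
Almost surely, $I(\tau)-\tilde I(\tau)\to0$.
\end{lem}
\begin{proof}
Define $\Lambda$ by $C_0\Lambda^{2/3}=2\tau$, and put $r:=\Lambda^{-0.29}$. Call $k$ \emph{usable} if $\Lambda^{0.9}\le\lambda_k\le\Lambda$ and $B(x_k,r)$ contains no cut point up to generation $n+1$. By Theorem \ref{loc}(b), for large $\tau$, every $\lambda_k\in[\Lambda^{0.9},\Lambda]$ has
\[|\varphi_k|\le\zeta:=\exp(-\Lambda^{0.005})\qquad\mbox{outside }B(x_k,r).\]
If such a $k$ is not usable, then at least half the mass of $\varphi_k^2$ lies within $2r$ of the cut points. By (P4), the number of these indices is at most $C3^nr^{2-\varepsilon}\Lambda^{2/3+\varepsilon}=o(\tau)$. With (P5), this shows that there are $2\tau-o(\tau)$ usable indices.

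Let $k$ be usable, and let $P$ be the piece containing $x_k$. Since $\varphi_k^2\le\Lambda$, we have $\mu(P)\ge1/(2\Lambda)$. Given $g$ of finite energy on $P$, extend it to be constant on each component of $\T\setminus P$. The eigenvalue equation and (\ref{sob}) give
\begin{equation}\label{quasi}
\left|\En_P(\varphi_k,g)-\lambda_k\int_P\varphi_kg\,d\mu\right|\le\Lambda\zeta\sup_P|g|\le C\Lambda^{3/2}\zeta\left(\|g\|_{L^2(P)}^2+\En_P(g,g)\right)^{1/2}.
\end{equation}
Expand $\varphi_k|_P=\sum_j b_j\psi_j$ in the eigenfunctions of $P$, whose eigenvalues we denote $\tilde\lambda_j$. Let $J$ be the set of $j$ with $|\tilde\lambda_j-\lambda_k|>1/\Lambda$, and take $g=\sum_{j\in J}\mathrm{sign}(\tilde\lambda_j-\lambda_k)b_j\psi_j$. The left-hand side of (\ref{quasi}) is then $U:=\sum_{j\in J}|\tilde\lambda_j-\lambda_k|b_j^2$, and the final bracket is at most $C\Lambda^2U$. Hence $\sum_{j\in J}b_j^2\le\Lambda U\le C\Lambda^6\zeta^2$.

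Thus $\varphi_k$ is within $C\Lambda^3\zeta$, in $L^2(\T)$, of a combination of eigenfunctions of $P$ whose eigenvalues are within $1/\Lambda$ of $\lambda_k$. There are at most $\Lambda$ usable indices and the $\varphi_k$ are orthonormal, so these combinations are linearly independent. By Hall's marriage theorem, we can match the usable indices injectively to eigenvalues of the pieces, with $k$ matched to an eigenvalue of its own piece lying within $1/\Lambda$ of $\lambda_k$.

Cutting the tree enlarges the domain of the form by at most $2\cdot3^{n+1}$ dimensions. So the pieces together have at most $N(\Lambda+1)+2\cdot3^{n+1}=2\tau+o(\tau)$ eigenvalues up to $\Lambda+1$. Therefore only $o(\tau)$ eigenvalues up to $\Lambda$ are unmatched in either family. Each of these changes $\tau(I-\tilde I)$ by at most $2L$. Each matched pair changes it by $o(1)$, uniformly, because the $f_j$ are uniformly continuous. The lemma follows.
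\end{proof}

We next study the three pieces descended from one piece of generation $n$, which we call a \emph{block}. A block of mass $\Delta$ contributes the points $\xi^{(l)}_j/(\beta_l\Delta)$, for $l=1,2,3$ and $j\ge1$. Here the $\xi^{(l)}$ are independent copies of $(\xi_j)$, independent of the Dirichlet vector $(\beta_l)$.

\begin{lem}\label{block}
Let $f\ge0$ be continuous and supported in $[-L,L]$. Set $g(t):=\exp(-\sum f(\xi-t))$, where the sum is over the points $\xi$ of a block of mass $\Delta$. Then $1-\E g(t)\le C\Delta$ for $t\ge2L$, and, as $\Delta\to0$ and $\Delta t\to\infty$,
\[1-\E g(t)=\Delta\left(\int(1-e^{-f})\,d\xi+o(1)\right).\]
\end{lem}
\begin{proof}
Since $\PP(\beta\le b)=\sqrt b$, given the sequence $(\xi_j)$, the points $\xi_j/(\beta\Delta)$ have intensity
\begin{equation}\label{intensity}
\frac{\Delta}{2(\Delta w)^{3/2}}\sum_{j:\,\xi_j\le\Delta w}\xi_j^{1/2}
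\end{equation}
at $w>0$. By Lemma \ref{moments}, the mean of (\ref{intensity}) is at most $C\Delta$, which proves the first claim. By (P5), it is asymptotic to $\Delta/3$ as $\Delta w\to\infty$. So $\sum(1-e^{-f(\xi-t)})$ has mean $\Delta(\int(1-e^{-f})d\xi+o(1))$.

This sum differs from $1-g(t)$ by at most $(V-1)_+$, where $V$ is the number of points of the block in $[t-L,t+L]$. It remains to show that $\E(V-1)_+=o(\Delta)$.

If two consecutive points of the same piece lie in this window, then $\xi_{j+1}-\xi_j\le2L\Delta$. Restrict the sum in (\ref{intensity}) to such $j$, and bound $\xi_j$ by $\Delta w$. Proposition \ref{nocluster} shows that these points contribute $o(\Delta)$.

Now consider two different pieces. The first has a point in the window with probability at most $C\Delta$. Given $\beta_1$ and $\xi^{(1)}$, the ratio $\beta':=\beta_2/(1-\beta_1)$ has the arcsine law, so it lies in a set $E$ with probability at most $C|E|^{1/2}$. For each $j$, the values of $\beta'$ that place the $j$th point of the second piece in the window form an interval of length at most $C/t$. This interval is empty unless $\xi_j^{(2)}\le2\Delta t$. By Lemma \ref{moments}, the union of the intervals has expected length at most $C\Delta$. Hence both pieces have a point in the window with probability at most $C\Delta^{3/2}$.
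\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Let $\mathcal G$ be generated by the masses up to generation $n$. Then $\tilde I(\tau)=\tau^{-1}\int_0^\tau\prod_ig_i(t)\,dt$, where the product is over blocks, and the functions $g_i$ are independent given $\mathcal G$.

Removing block $i$ changes $\tilde I(\tau)$ by at most $2L/\tau$ times its number of points below $\tau+L$. By Lemma \ref{moments}, this number has conditional second moment at most $C(1+\Delta_i^2\tau^2)$. The Efron-Stein inequality and (\ref{squares}) give
\[\E\left(\tilde I(\tau)-\E[\tilde I(\tau)|\mathcal G]\right)^2\le C\left(3^n\tau^{-2}+(3/5)^n\right)\le C\tau^{-0.05}.\]
So this difference tends to zero almost surely along any geometric sequence of values of $\tau$.

To evaluate the conditional mean, take $t\in[\sqrt\tau,\tau]$. The blocks with $\Delta_i\le\tau^{-1/4}$ have total mass at most $3^n\tau^{-1/4}\to0$. All other blocks have $\Delta_it\ge\tau^{1/4}$, and $\max_i\Delta_i\to0$ almost surely. Lemma \ref{block} therefore shows that, almost surely and uniformly in such $t$,
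\begin{equation}\label{laplace}
\prod_i\E[g_i(t)|\mathcal G]\to\exp\left(-\iint\big(1-e^{-f(\xi,x)}\big)\,d\xi\,\mu(dx)\right).
\end{equation}
By Lemma \ref{match}, $I(\tau)$ has the same limit along geometric sequences. As $\tau I(\tau)$ is increasing and the common ratio can be arbitrarily close to one, the full limit exists.

Almost surely, this holds simultaneously for all $n_0$ and all choices of the $f_j$ from a countable family that is dense among non-negative continuous functions supported in $[-L,L]$, for each integer $L$. The diameters of the pieces tend to zero, and $\tau^{-1}\int_0^\tau\#\{k:|\xi_k-t|\le L\}dt$ is bounded by (P5). Uniform approximation thus extends the convergence to every continuous, compactly supported $f\ge0$ on $\mathbb{R}\times\T$. The right-hand side of (\ref{laplace}) is the Laplace functional of the stated Poisson process, which proves the first assertion.

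In particular, the probability that $[t,t+a]$ contains no $\xi_k$ tends to $e^{-a}$. Since the last gap before $\tau$ is $o(\tau)$ by (P5), this says that
\[\frac1\tau\sum_{k:\,\xi_k\le\tau}(\xi_{k+1}-\xi_k-a)_+\to e^{-a}.\]
These functions of $a$ are convex, so their derivatives converge for $a>0$. With (P5), this is (\ref{gaps}). The case $a=0$ follows from simplicity.
\end{proof}

\section{Random walks on graphs}\label{graphsec}

The passage to graphs uses only the continuity of the spectrum in the resistance metric, in the spirit of \cite{C18}.

\begin{proof}[Proof of Corollary \ref{graphs}]
By Skorohod's theorem, we may suppose that the convergence (\ref{ghp}) holds almost surely, with all the spaces embedded isometrically in one compact metric space $(\mathcal Z,d)$. For a probability measure $\pi$ on $\mathcal Z$, let
\[\Gamma_\pi(x,y):=-\frac12\iint\big(d(x,y)-d(x,y')-d(x',y)+d(x',y')\big)\,\pi(dx')\pi(dy').\]
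For a resistance metric, the Green kernel killed at $\rho$ is $\frac12(d(\rho,x)+d(\rho,y)-d(x,y))$. The kernel $\Gamma_\pi$ is its centring, and so is the kernel of the inverse Laplacian on functions of mean zero. Thus the non-zero eigenvalues of $\Gamma_{\pi_n}$ on $L^2(\pi_n)$ are the $1/\lambda_k^n$, and those of $\Gamma_\mu$ on $L^2(\mu)$ are the $1/\lambda_k$.

These kernels are uniformly Lipschitz, and $\Gamma_{\pi_n}\to\Gamma_\mu$ uniformly. Realise $\pi_n$ and $\mu$ as the laws of an almost surely convergent sequence and its limit. The operators lifted to the $L^2$ space of this coupling then converge in Hilbert-Schmidt norm. So $\lambda_k^n\to\lambda_k$ for each $k$. By Theorem \ref{loc}(a), the eigenfunctions converge in $L^2$ up to sign. Extended to $\mathcal Z$ by $\varphi=\lambda\Gamma\varphi$, they therefore converge uniformly. Every limit point of $(x_K^n)_{n\ge1}$ is a maximum point of $|\varphi_K|$.

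The first claim now follows from Theorem \ref{loc}(b), on increasing $C$ by one. The second follows from (\ref{gaps}), where the convergence is uniform in $a$ because the limit is continuous.
\end{proof}

\appendix
\section{Index of notation}

\begin{center}
\begin{tabular}{cll}
$Q_\Lambda$ & Sum of squared eigenfunctions up to $\Lambda$. & (\ref{sob})\\
$m_T$ & Weyl function of a rooted tree. & (\ref{weylfn})\\
$\Theta$, $\Sp_t$ & It\^o measure on trees, and the spinal tree. & Section \ref{prelim}\\
$A_y$, $D_y$ & The two trees formed by cutting at $y$. & (P3)\\
$v_t$, $M_t$, $Z_t$ & Solution, transfer matrix and number of zeros. & Section \ref{branch}\\
$X_t$ & Deviation from typical growth and oscillation. & (\ref{xdef})\\
$\omega_k$ & Weight given by $\varphi_k$ to small sub-trees. & (\ref{omega})\\
$I$, $\tilde I$ & Laplace functionals before and after cutting. & Section \ref{poissec}
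\end{tabular}
\end{center}

\end{document}
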